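\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\coh}{H}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

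\title[Property FW and Cremona rigidity]{On property FW and Cremona rigidity for higher-rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Zhao's regularization theorem for birational actions of irreducible higher-rank lattices on complex projective surfaces. We deduce it from property FW, which was conjectured for these lattices by Cornulier and which we prove here. The main step consists in maximizing a concave quadratic function on a set of bounded flows. The proof needs no superrigidity theorem, no duality for arithmetic groups, and no classification of subgroups of the Cremona group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Zimmer's program for surfaces}
Zimmer's program~\cite{Zimmer} asks how much of the rigidity of linear representations of higher-rank lattices survives for non-linear actions. For birational actions on surfaces, the first answers were given by D\'eserti~\cite{Deserti} and by Cantat~\cite{Cantat}, who treated all groups with Kazhdan's property~(T). Lattices in products of rank-one groups need not have this property, and the general case was settled only recently by Zhao~\cite{Zhao}.

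Zhao's proof has two halves. The first reduces the problem to the de Jonqui\`eres group. It combines the superrigidity theorems of Margulis and Monod, the normal subgroup theorem, the classification of actions of rank-one groups on the infinite-dimensional hyperbolic space, the gap for dynamical degrees, and the description of the elementary subgroups of the Cremona group. The second half uses Borel--Serre duality and Steinberg modules to find a fixed vertex in a cube complex whose hyperplane stabilizers are solvable. We replace both halves by one argument in a Hilbert space.

\subsection{Regularizability and property FW}
In the terminology of~\cite{Zhao}, a subgroup $\Lambda<\Bir(S)$ is \emph{virtually isotopically projectively regularizable} if some birational map from $S$ to a smooth projective surface $Y$ conjugates $\Lambda$ into $\Aut(Y)$, and a finite-index subgroup of $\Lambda$ into $\Aut^0(Y)$.

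Let a group $\Lambda$ act on a set $X$. A subset $A\subset X$ is \emph{commensurated} if $A\sd\gamma A$ is finite for all $\gamma\in\Lambda$. The group has \emph{property FW} if, in every action, every commensurated subset differs from an invariant subset by a finite set. This property follows from property~(T), passes to quotients, and passes to and from finite-index subgroups; see~\cite{CornulierFW}. Its relevance to regularization was discovered by Cantat--Cornulier~\cite{CC} and developed by Lonjou--Urech~\cite{LU}.

Cornulier~\cite{CornulierLattices} conjectured that irreducible higher-rank lattices have property FW. He proved this when one simple factor has property~(T), and showed in general that a counterexample $X$ must carry an invariant mean; see also Wr\'obel~\cite{Wrobel}. Property FW amounts to a fixed-point property on CAT(0) cube complexes. Finite-dimensional complexes are treated in Caprace's appendix to~\cite{CFI}, and Chatterji--Messaci~\cite{CM} obtain restrictions in infinite dimension. Machado--Yifrach~\cite{MY} recently solved the related Stuck--Zimmer problem for lattices by means of local spectral gap, which we do not use. To our knowledge Cornulier's conjecture was still open, for example for uniform lattices in $\PSL(2,\bR)^2$.

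\subsection{Main results}
Throughout, $G=G_1\times\dots\times G_n$ is a product of non-compact connected simple Lie groups with trivial center, the real rank of $G$ is at least $2$, and $\Gamma<G$ is an irreducible lattice.

\begin{mainthm}[Zhao~{\cite[Theorem~1]{Zhao}}]\label{main:reg}
For every complex projective surface $S$, the image of every homomorphism $\Gamma\to\Bir(S)$ is virtually isotopically projectively regularizable.
\end{mainthm}

We obtain it from the following statement.

\begin{mainthm}\label{main:FW}
The group $\Gamma$ has property FW.
\end{mainthm}

That Theorem~\ref{main:FW} implies Theorem~\ref{main:reg} is known from~\cite[\S 1.4]{CC}, so a reader familiar with that paper needs only \S\ref{sec:FW}. We include a short direct proof of the implication in \S\ref{sec:surfaces}. Since property FW passes to finite-index overgroups, both theorems also hold if the $G_i$ are only Zariski connected. Theorem~\ref{main:FW} moreover extends \cite[Theorems~3 and~4]{Zhao} from solvable subgroups to all subgroups of infinite index:

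\begin{mainthm}\label{main:cube}
If $K<\Gamma$ has infinite index, then $\coh^1(\Gamma,R[\Gamma/K])=0$ for every abelian group $R$. An action of $\Gamma$ on a CAT(0) cube complex whose hyperplane stabilizers have infinite index fixes a vertex.
\end{mainthm}

Here is the idea of the proof of Theorem~\ref{main:FW}. A counterexample gives a cut in a homogeneous space $G/K$, and a bounded flow with positive flux across the cut. An optimal such flow can be chosen along a single factor $G_i$, and is then almost invariant under the other factors. In the limit it is invariant, hence constant. But a constant flow has no flux, because $G$ is perfect.

For uniform lattices, the main outside inputs are property~(T) when $n=1$ and Furstenberg's lemma on invariant measures. For non-uniform lattices we add the integrability statement of Theorem~\ref{thm:int}, which is also used in~\cite{Zhao}.

\section{Property FW via bounded flows}\label{sec:FW}

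In this section we assume that $\Gamma$ does not have property FW, and reach a contradiction. Lattices in simple groups of higher rank have property~(T) \cite{BHV}, so $n\ge2$. Let $p_i:G\to G_i$ be the projection and $H_i$ its kernel. By irreducibility, $p_i|_\Gamma$ is injective with dense image \cite[Ch.~V]{Raghunathan}. Fix a finite symmetric generating set $\Sigma$ of $\Gamma$, with word length $|\cdot|$.

\subsection{Induction}
Let $A$ be a commensurated subset of a $\Gamma$-set $X$ that witnesses the failure of property FW. Only finitely many orbits meet $\bigcup_{\sigma\in\Sigma}(A\sd\sigma A)$, and every other orbit lies in $A$ or in its complement. We may therefore assume that $X=\Gamma/K$ and that $A$ and $X\smallsetminus A$ are both infinite.

\begin{thm}[{\cite[\S 2]{Shalom}; see also \cite[Appendix~B]{Monod}}]\label{thm:int}
There is a Borel set $D$ with $G=\bigsqcup_{\gamma\in\Gamma}D\gamma$ such that the map $\tau:G\to\Gamma$ defined by $g\in D\tau(g)$ satisfies $\int_D|\tau(sg)|\,dg<\infty$ for every $s\in G$.
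\end{thm}

If $\Gamma$ is uniform, any relatively compact fundamental domain works. The non-uniform case rests on arithmeticity, reduction theory and~\cite{LMR}.

Put $Z=G/K=\bigsqcup_{x\in X}Dx$, with its $G$-invariant measure. Let $f$ be the indicator function of $DA$, so that $f(gx)=\one_A(\tau(g)x)$ for $g\in G$ and $x\in X$. For a real function $u$ on $Z$ write
\[
u^g(z)=u(gz),\qquad \nabla_gu=u^g-u,\qquad\text{so that}\quad\nabla_{gh}u=(\nabla_gu)^h+\nabla_hu .
\]
Since $\#(A\sd\gamma A)=O(|\gamma|)$, Theorem~\ref{thm:int} gives
\[
\|\nabla_sf\|_1=\int_D\#\bigl(A\sd\tau(sg)A\bigr)\,dg<\infty\qquad(s\in G).
\]
This function of $s$ is measurable, symmetric and subadditive, hence bounded on compact sets by Steinhaus' theorem. The map $s\mapsto\int_Z\nabla_sf$ is a homomorphism from the perfect group $G$ to $\bR$, so
\begin{equation}\label{eq:zero}
\int_Z\nabla_sf=0\qquad(s\in G).
\end{equation}

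Choose a compact identity neighborhood $U=U_1\times\dots\times U_n$ with $U^{-1}U\cap\Gamma=\{1\}$, and normalize the Haar measures so that each $U_i$ has measure $1$. Let $\Omega$ be the disjoint union of the compact sets $\Omega_i=U_i\,p_i(\Sigma)\,U_i^{-1}\subset G_i$, each carrying the Haar measure of $G_i$.

A \emph{flow} is an element $\theta\in L^2(\Omega\times Z)$. One should think of $\theta(s,z)$ as an amount of mass sent from $z$ to $sz$. We write $\theta_s=\theta(s,\cdot)$ and $\theta^g(s,z)=\theta(s,gz)$, and we let $\theta^{(i)}$ be the product of $\theta$ with the indicator function of $\Omega_i\times Z$. Norms without a subscript are $L^2$-norms.

Set $\nabla u(s,z)=\nabla_su(z)$. Then $\nabla f\in L^1\cap L^2(\Omega\times Z)$, and the affine space
\[
\cA=f+L^2(Z)
\]
is $G$-invariant. The operator $\nabla:L^2(Z)\to L^2(\Omega\times Z)$ is bounded, with adjoint $\nabla^*\theta=\int_\Omega\nabla_{s^{-1}}\theta_s\,ds$. Since distinct factors of $G$ commute, we have the Bochner-type identity
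\begin{equation}\label{eq:bochner}
\|\nabla^*\theta\|^2=\sum_i\|\nabla^*\theta^{(i)}\|^2+\sum_{i\ne j}\int_{\Omega_i}\int_{\Omega_j}\langle\nabla_t\theta_s,\nabla_s\theta_t\rangle\,dt\,ds .
\end{equation}

\begin{rem}\label{rem:subgroup}
A subgroup of $G$ that contains almost every element of $\Omega_i$ contains $G_i$, by Steinhaus' theorem and connectedness. In particular, if $\|\nabla u_k\|\to0$, then along a subsequence $\|\nabla_su_k\|\to0$ for almost every $s\in\Omega$, and therefore $\|\nabla_gu_k\|\to0$ for every $g\in G$.
\end{rem}

\subsection{Almost invariant functions}
The two lemmas of this subsection are known in substance. The first is a case of Shalom's splitting of reduced cohomology~\cite{Shalom}, as used in~\cite{CornulierLattices}. The second is a variant of the Zariski density of co-amenable subgroups, which goes back to Guivarc'h; see~\cite[\S 5.5]{Bekka}.

\begin{lem}\label{lem:almost}
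There are $u_k\in\cA$ with $\|\nabla u_k\|\to0$.
\end{lem}

\begin{proof}
Let $\omega$ be the orthogonal projection of $\nabla f$ to $\ker\nabla^*=(\nabla L^2(Z))^\perp$. Then $\omega=\lim\nabla u_k$ for some $u_k\in\cA$, and we must show that $\omega=0$. For $i\ne j$ and almost all $(s,t)\in\Omega_i\times\Omega_j$ we have $\nabla_t\omega_s=\nabla_s\omega_t$, because this holds for each $\nabla u_k$. All terms on the right of \eqref{eq:bochner} are thus non-negative for $\theta=\omega$, so they vanish. By Remark~\ref{rem:subgroup}, $\omega_s$ is $H_i$-invariant for almost every $s\in\Omega_i$.

It remains to see that an $H_i$-invariant function $\xi\in L^2(Z)$ is zero. Since $H_i$ is normal, we may convolve with an approximate identity in $C_c(G)$ and assume that $\xi$ is continuous. By Fubini's theorem, $\sum_{x\in X}\xi(gx)^2<\infty$ for some $g\in G$, so the countable set $\xi(gX)\cup\{0\}$ is closed. It contains $\xi(Z)$, because $H_igX$ is dense in $Z$. As $Z$ is connected, $\xi$ is constant. As $Z$ has infinite measure, $\xi=0$.
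\end{proof}

\begin{lem}\label{lem:ergodic}
Each $p_i(K)$ is dense in $G_i$. Consequently, every $H_i$-invariant element of $L^\infty(Z)$ is constant.
\end{lem}

\begin{proof}
The function $f$ takes each of the values $0$ and $1$ on a set of infinite measure, so $\cA$ contains no constant. Hence $\nabla f\notin\nabla L^2(Z)$, and by Lemma~\ref{lem:almost} the range of $\nabla$ is not closed. There are therefore unit vectors $h_k\in L^2(Z)$ with $\|\nabla h_k\|\to0$. By Remark~\ref{rem:subgroup} we may assume that the probability densities $h_k^2$ satisfy $\|\nabla_g(h_k^2)\|_1\le2\|\nabla_gh_k\|\to0$ for all $g\in G$.

It follows that, for every $j$, there is no $G_j$-equivariant Borel map from $Z$ to a Grassmannian of non-zero proper subspaces of the Lie algebra $\mathfrak g_j$. Indeed, a weak limit of the images of the measures $h_k^2\,dz$ would be a $G_j$-invariant probability measure. Furstenberg's lemma~\cite{Furstenberg} says that such a measure, on the projective space of any finite-dimensional representation of $G_j$, is carried by the fixed points. A fixed point in the Grassmannian would be a non-zero proper ideal of $\mathfrak g_j$.

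Let $L$ be the closure of $p_i(K)$ and $\mathfrak l$ its Lie algebra. The map $gK\mapsto\Ad(p_i(g))\mathfrak l$ shows that $L=G_i$ or $L$ is discrete. In the latter case, choose a Borel fundamental domain for $G_i/L$. Since $p_i|_K$ is injective, each $z\in Z$ has a unique representative $g(z)\in G$ whose $i$-th coordinate lies in this domain. For $j\ne i$ and a line $\ell\subset\mathfrak g_j$, the map $z\mapsto\Ad(p_j(g(z)))\ell$ is $G_j$-equivariant, which is impossible. So $L=G_i$.

Finally, an $H_i$-invariant element of $L^\infty(Z)$ is an element of $L^\infty(G_i)$ that is right-invariant under $p_i(K)$, hence under $L$.
\end{proof}

\subsection{Bounded flows}
We first construct flows across the cut, following a path in the Schreier graph.

\begin{lem}\label{lem:path}
There are a constant $C$ and flows $\eta_N$, $N\ge1$, such that
\[
|\eta_N|\le C,\qquad\|\eta_N\|^2\le CN,\qquad\|\nabla^*\eta_N\|^2\le C/N,\qquad\langle\eta_N,\nabla f\rangle\to1 .
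\]
\end{lem}

\begin{proof}
The functions $\phi_x=\one_{Ux}$, $x\in X$, are orthonormal. For $\sigma\in\Sigma$, we transport $\phi_x$ to $\phi_{\sigma x}$ by changing one coordinate at a time. Put $V_0=U$ and $V_j=V_{j-1}\,p_j(\sigma)$, so that $V_n=U\sigma$, and let
\[
E_\sigma=\bigsqcup_{j=1}^n\{(s,g)\in\Omega_j\times G:\ g\in V_{j-1},\ sg\in V_j\}.
\]
By the choice of $\Omega_j$, the $j$-th piece has measure $1$, and the maps $(s,g)\mapsto g$ and $(s,g)\mapsto sg$ send its measure to the Haar measure on $V_{j-1}$ and on $V_j$ respectively. Hence $\eta_{\sigma,x}(s,z)=\#\{g:(s,g)\in E_\sigma,\ gx=z\}$ has integral $n$ and, by telescoping,
\[
\langle\eta_{\sigma,x},\nabla u\rangle=\langle\phi_{\sigma x}-\phi_x,u\rangle\qquad\text{for }u\in L^2_{\mathrm{loc}}(Z).
\]
A compact subset of $G$ meets each coset $g\Gamma$ in a bounded number of points, so $\sum_{\sigma,x}\eta_{\sigma,x}\le C_0$ for some constant $C_0\ge1$.

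The Schreier graph of $(X,\Sigma)$ is connected and locally finite, and only finitely many edges leave $A$. By K\"onig's lemma, both $A$ and its complement contain a ray. Joining the two rays by a shortest path, we get distinct points $x_k$, $k\in\bZ$, with $x_{k+1}=\sigma_kx_k$ and $\sigma_k\in\Sigma$, such that $x_k\in A$ and $x_{-k}\notin A$ for large $k$. Define
\[
\eta_N=\sum_{|k|<N}\Bigl(1-\frac{|k|}N\Bigr)\eta_{\sigma_k,x_k}.
\]
Then $0\le\eta_N\le C_0$, the integral of $\eta_N$ is $nN$, and
\[
\langle\eta_N,\nabla u\rangle=\frac1N\sum_{k=1}^N\langle\phi_{x_k}-\phi_{x_{1-k}},u\rangle .
\]
In particular $\|\nabla^*\eta_N\|^2=2/N$, and the three bounds hold with $C=nC_0$. For fixed $\gamma\in\Gamma$ we have $\one_A(\gamma x_k)=\one_A(x_k)$ when $|k|$ is large. By dominated convergence, $\langle\phi_{x_k},f\rangle=\int_U\one_A(\tau(g)x_k)\,dg$ tends to $1$ as $k\to+\infty$ and to $0$ as $k\to-\infty$. This gives the last assertion.
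\end{proof}

The next proposition is the main step. Its variational problem is of a kind familiar from the dual approach to total variation minimization~\cite{Chambolle}, and Step~3 is the usual proof that proximal maps are non-expansive~\cite{Moreau}.

\begin{prop}\label{prop:key}
There is $c>0$ with the following property. For every $u\in\cA$ there are an index $i$ and a flow $\theta$ such that
\[
|\theta|\le1,\qquad\langle\theta,\nabla f\rangle\ge c,\qquad\|\theta^g-\theta\|\le\|\nabla_gu\|\quad\text{for all }g\in H_i .
\]
\end{prop}

\begin{proof}
Let $\cB$ be the set of flows with $|\theta|\le1$, and let $\cB_i\subset\cB$ consist of those that vanish outside $\Omega_i\times Z$. For $N\ge1$, consider
\[
Q_u(\theta)=\langle\theta,\nabla u\rangle-\frac1{2N}\|\theta\|^2-\frac N2\|\nabla^*\theta\|^2 .
\]
This function is continuous and strongly concave. On any non-empty closed convex set of flows it therefore has a unique maximizer $\theta$, which satisfies
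\begin{equation}\label{eq:var}
\bigl\langle\theta'-\theta,\ \nabla(Nu-N^2\nabla^*\theta)-\theta\bigr\rangle\le0\qquad\text{for all $\theta'$ in the set.}
\end{equation}
By Lemma~\ref{lem:path}, $\eta_N/(2C)\in\cB$ and
\[
Q_u\Bigl(\frac{\eta_N}{2C}\Bigr)\ge\frac{\langle\eta_N,\nabla f\rangle+\langle\nabla^*\eta_N,u-f\rangle}{2C}-\frac1{4C}\longrightarrow\frac1{4C}.
\]
Put $c=1/(16nC)$, which does not depend on $u$. Fix $N$ so large that $\max_{\cB}Q_u\ge2nc$ and $\|u-f\|^2\le2Nc$.

\smallskip
\emph{Step 1: one factor suffices.} Let $\beta$ maximize $Q_u$ on $\cB$, and put $v=Nu-N^2\nabla^*\beta$. By \eqref{eq:var}, $\beta$ is the point of $\cB$ nearest to $\nabla v$. Thus $\beta=\psi(\nabla v)$, where $\psi(a)=\max(-1,\min(a,1))$. Let $s\in\Omega_i$ and $t\in\Omega_j$ with $i\ne j$. Since $\psi$ is non-decreasing, both $\nabla_t\psi(\nabla_sv)$ and $\nabla_s\psi(\nabla_tv)$ are non-negative where $\nabla_t\nabla_sv=\nabla_s\nabla_tv$ is non-negative, and both are non-positive elsewhere. Their product is therefore non-negative, and \eqref{eq:bochner} gives $\|\nabla^*\beta\|^2\ge\sum_i\|\nabla^*\beta^{(i)}\|^2$. Hence
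\[
\sum_iQ_u(\beta^{(i)})\ge Q_u(\beta)\ge2nc .
\]
Choose $i$ with $Q_u(\beta^{(i)})\ge2c$, and let $\theta$ be the maximizer of $Q_u$ on $\cB_i$.

\smallskip
\emph{Step 2: the flux.} Since $Q_u(\theta)\ge2c$,
\[
\langle\theta,\nabla f\rangle\ge2c+\frac N2\|\nabla^*\theta\|^2-\langle\nabla^*\theta,u-f\rangle\ge2c-\frac{\|u-f\|^2}{2N}\ge c .
\]

\smallskip
\emph{Step 3: almost invariance.} An element $g\in H_i$ preserves the measure of $Z$ and commutes with every element of $\Omega_i$. So $\theta^g$ maximizes $Q_{u^g}$ on $\cB_i$. Put $\zeta=\theta^g-\theta$. Adding the inequalities \eqref{eq:var} for the two maximizers, each tested against the other, we get
\[
\|\zeta\|^2\le N\langle\nabla^*\zeta,\nabla_gu\rangle-N^2\|\nabla^*\zeta\|^2\le\tfrac14\|\nabla_gu\|^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{main:FW}}
\begin{proof}
By Lemma~\ref{lem:almost} and Remark~\ref{rem:subgroup}, there are $u_k\in\cA$ with $\|\nabla_gu_k\|\to0$ for all $g\in G$. Apply Proposition~\ref{prop:key} to each $u_k$. Along a subsequence, the index $i$ is constant and the resulting flows converge weak-$*$ to some $\theta\in L^\infty(\Omega\times Z)$. The limit satisfies $\theta^g=\theta$ for all $g\in H_i$. Since $\nabla f\in L^1$, it also satisfies $\langle\theta,\nabla f\rangle\ge c$. By Fubini's theorem and Lemma~\ref{lem:ergodic}, for almost every $s$ the function $\theta_s$ is a constant $a(s)$. Now \eqref{eq:zero} gives
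\[
0<c\le\langle\theta,\nabla f\rangle=\int_\Omega a(s)\Bigl(\int_Z\nabla_sf\Bigr)ds=0,
\]
a contradiction.
\end{proof}

\section{Actions on CAT(0) cube complexes}\label{sec:cube}
This section is not needed for Theorem~\ref{main:reg}. It records standard consequences of property FW; compare~\cite[\S 7]{CornulierFW}.

\begin{proof}[Proof of Theorem~\ref{main:cube}]
Let $X=\Gamma/K$ and let $b:\Gamma\to R[X]$ be a cocycle. The formula $\gamma(x,r)=(\gamma x,\,r+b(\gamma)(\gamma x))$ defines an action on $X\times R$ that commensurates $X\times\{0\}$. By Theorem~\ref{main:FW}, some invariant set $B$ differs from $X\times\{0\}$ by a finite set. The fibers of $B\to X$ all have the same cardinality, which is $1$ because $X$ is infinite. So $B$ is the graph of some $a\in R[X]$, and its invariance reads $b(\gamma)=a-\gamma a$.

A group with property FW preserves a cube in every CAT(0) cube complex on which it acts~\cite{CornulierFW}. A hyperplane crossing this cube would have a stabilizer of finite index. So the cube is a vertex.
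\end{proof}

\section{Actions on projective surfaces}\label{sec:surfaces}

\subsection{The Picard--Manin lattice}
We may assume that $S$ is smooth. A \emph{model} is a smooth projective surface $Y$ with a birational map to $S$. Let $\cP$ be the set of closed points of all models, two points being identified when they have the same local ring in $\bC(S)$. The group $\Bir(S)$ permutes the models and acts on $\cP$.

Let $\cP(Y)\subset\cP$ consist of the points of $Y$ and the points infinitely near to them. Blowing up $p\in Y$ removes exactly $p$ from $\cP(Y)$, and any two models have a common iterated blow-up. Hence $\cP(S)$ is commensurated by $\Bir(S)$. This is the wall structure of the blow-up complex of~\cite{LU}.

Let $\cN$ be the direct limit, under pull-back, of the lattices $\Num(Y)$ of divisors modulo numerical equivalence. The group $\Bir(S)$ acts on $\cN$ and preserves the intersection form. The exceptional curve of the blow-up of $p\in\cP$ defines a class $e_p\in\cN$, with $e_p^2=-1$ and $\gamma e_p=e_{\gamma p}$. There is an orthogonal decomposition
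\begin{equation}\label{eq:PM}
\cN=\Num(S)\oplus\bigoplus_{p\in\cP(S)}\bZ e_p .
\end{equation}
Let $\bH$ be the hyperbolic space of classes of square $1$ in the positive cone of the completion of $\cN\otimes\bR$; see~\cite{Cantat}. As in~\cite{Zhao}, we use the following form of Weil's regularization of groups of bounded degree.

\begin{thm}[{\cite[Proposition~3.10]{Cantat}}]\label{thm:weil}
A subgroup of $\Bir(S)$ with a fixed point in $\bH$ is virtually isotopically projectively regularizable.
\end{thm}

\subsection{Proof of Theorem~\ref{main:reg}}
\begin{proof}
We first find an invariant sublattice of finite rank. By Theorem~\ref{main:FW}, there is a $\Gamma$-invariant set $B\subset\cP$ with $B\sd\cP(S)$ finite. After removing finitely many finite orbits from $B$, we may assume that every point of $F=B\smallsetminus\cP(S)$ has an infinite orbit.

Let $p,q\in B$ be distinct. A group is never a finite union of cosets of infinite-index subgroups~\cite{Neumann}, so some $\gamma\in\Gamma$ sends both $p$ and $q$ outside $F$, that is, into $\cP(S)$. Thus $e_p\cdot e_q=0$. The sublattice
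\[
V=\{v\in\cN:\ v\cdot e_p=0\text{ for all }p\in B\}
\]
is $\Gamma$-invariant, and has finite rank by \eqref{eq:PM}. If $a$ is an ample class on $S$, then $V$ contains $h=a+\sum_{p\in F}(a\cdot e_p)e_p$, and $h^2=h\cdot a>0$. By the Hodge index theorem, $V$ has signature $(1,r)$ for some $r\ge0$. So $\Gamma$ acts on $\bH^r=\bH\cap(V\otimes\bR)$ through a discrete group $\Delta$. By Theorem~\ref{thm:weil}, it suffices to prove that $\Delta$ is finite, or equivalently that its limit set is empty.

If the limit set is a single point, then $\Delta$ is infinite, finitely generated and virtually abelian. A finite-index subgroup of $\Gamma$ then maps onto $\bZ$. This contradicts Theorem~\ref{main:FW}, because $\bZ$ commensurates a half-line.

If there are two distinct limit points, we use rational hyperplanes as walls, as in~\cite{BHW}. Represent the two points by isotropic vectors $\xi_\pm$ in the closed positive cone, and choose $w\in V$ with $w\cdot\xi_+>0>w\cdot\xi_-$. The numbers $\gamma w\cdot h=w\cdot\gamma^{-1}h$ are unbounded above and below, so
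\[
W=\{w'\in\Gamma w:\ w'\cdot h>0\}
\]
is infinite and has infinite complement in the orbit $\Gamma w$. Each element of $W\sd\gamma W$ has square $w^2$ and is orthogonal to some vector $y$ of the compact segment $[h,\gamma h]$. The form is negative definite on every such $y^\perp$, so $W\sd\gamma W$ is a bounded subset of the lattice $V$, hence finite. Thus $W$ is commensurated, which again contradicts Theorem~\ref{main:FW}.
\end{proof}

\end{document}
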